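# The limit law of Hecke matrix elements for quantum cat maps in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kelmer computed the variance of Hecke matrix elements for quantum cat maps, first on $\mathbb T^4$ and then for maps of $\mathbb T^{2d}$ without invariant rational isotropic subspaces. We determine the whole limit law, for every symplectic map with distinct eigenvalues and for all large prime values of the inverse Planck constant. This proves the distribution conjectures of Kurlberg–Rudnick and Kelmer. The law also holds in shrinking spectral windows, and for elementary observables we obtain a power-saving rate. Finally, we remove the isotropy hypothesis from the variance theorem.

## 1. Introduction

### 1.1 Setting

Fix $A\in \mathrm{Sp}(2d,\mathbb Z)$ with $2d$ distinct eigenvalues. It acts on row vectors $n=(n^1,n^2)$ and preserves $\omega(m,n)=m^1\cdot n^2-m^2\cdot n^1$. Throughout, the inverse Planck constant is a sufficiently large prime $p$. With $e(x)=e^{2\pi ix}$, define operators on $L^2(\mathbb F_p^d)$ by
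$$T_p(n)\phi(y)=e\Big(\frac{n^1\cdot n^2}{2p}+\frac{n^2\cdot y}{p}\Big)\phi(y+n^1),\qquad \mathrm{Op}(f)=\sum_n\hat f(n)T_p(n).$$
Put $\epsilon(n)=(-1)^{n^1\cdot n^2}$ and $W(n)=\epsilon(n)T_p(n)$. Then $W(n)$ depends only on $n \bmod p$.

Each $B\in\mathrm{Sp}(2d,\mathbb F_p)$ has a unitary quantization $U(B)$, unique up to phase, with $U(B)^{-1}W(n)U(B)=W(nB)$. The usual parity condition on $A$ turns this into the exact Egorov identity for $\mathrm{Op}$. We do not need that condition.

Let $C_p$ be the centralizer of $A$ in $\mathrm{Sp}(2d,\mathbb F_p)$. A *Hecke basis* $\{\phi_j\}$ is an orthonormal basis of joint eigenfunctions of $U(C_p)$. Write $U(A)\phi_j=\zeta_j\phi_j$. Call $\phi_j$ *regular* if its joint eigenspace is one-dimensional. The quantum variance is
$$S_2(f,p)=p^{-d}\sum_j\Big|\langle \mathrm{Op}(f)\phi_j,\phi_j\rangle-\int f\Big|^2 .$$

### 1.2 Previous results

Kelmer [Ke1] treated $d=2$ when $A$ preserves two rational symplectic planes. For $f=e(n\cdot x)$ with $n\ne0$, he proved $S_2=p^{-\kappa}+O(p^{-\kappa-1})$. Here $\kappa=1$ if $n$ lies in one of the planes, and $\kappa=2$ otherwise. He observed numerically that the limit law is that of a product of $\kappa$ semicircle variables.

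In [Ke2, Theorem 4] he extended the variance formula to all $d$ and all smooth $f$, provided $A$ has no nonzero invariant rational isotropic subspace. For the remaining maps he constructed scarred eigenfunctions and remarked that the variance has no definite behaviour.

The limit law was conjectured by Kurlberg and Rudnick for $d=1$ [KR, Conjecture 1] and by Kelmer in higher dimension [Ke2, Conjectures 5 and 6]. Low moments are computed in [KR, Ke2, R], and sharp individual bounds are proved in [GH, Ke2]. Sums of matrix elements over spectral windows are studied in [KRR, R].

The matrix elements are products of exponential sums over one-dimensional tori, which may be split or non-split. Katz [Ka1] proved the semicircle law for the split sums; see also [F]. He also gave criteria for independence, so the qualitative split case of Kelmer's Conjecture 5 should be credited to him. His general uniform estimate [Ka1, Ch. 28] is exponential in the degree of the test polynomial, which gives a logarithmic rate of convergence; compare [KU].

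General equidistribution theorems are known for commutative algebraic groups over extensions of a fixed finite field [FFK, Z], and for split tori in varying characteristic [BS]. I know of no earlier proof of the Kurlberg–Rudnick or Kelmer conjectures for all primes.

### 1.3 Notation for the results

Put $R=A+A^{-1}$ and $J=A-A^{-1}$. The eigenvalues $\pm1$ of a symplectic matrix have even multiplicity, so they do not occur for $A$. Hence $J^2=R^2-4$ is invertible.

The algebra $F=\mathbb Q[R]$ is a product of number fields $F_\theta$, whose degrees $d_\theta$ sum to $d$. Correspondingly $\mathbb Q^{2d}=\bigoplus E_\theta$, where $E_\theta$ is a plane over $F_\theta$. Define $F$-valued forms $\Omega$ and $Q$ by
$$\mathrm{Tr}_{F/\mathbb Q}\big(a\,\Omega(m,n)\big)=\omega(ma,n)\quad(a\in F),\qquad Q(n)=\tfrac14\Omega(nJ,n).$$
Since $R$ is self-adjoint for $\omega$, the component $\Omega_\theta$ is an $F_\theta$-bilinear symplectic form on $E_\theta$. The operator $J$ is skew-adjoint for it. Up to normalization, $Q$ is the invariant quadratic form used in [KR, Ke2].

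Call a component $n_\theta$ *null* if $n_\theta\ne0$ and $Q_\theta(n)=0$. Equivalently, $n_\theta$ is an eigenvector of $J$ over $F_\theta$. If $E_\theta$ has null vectors, they lie on two $F_\theta$-lines, and these lines are invariant rational isotropic subspaces.

The *label* $\nu=(\nu_\theta)$ of a nonzero $n\in\mathbb Z^{2d}$ is defined by $\nu_\theta=\ast$ if $n_\theta=0$, and $\nu_\theta=Q_\theta(n)$ otherwise. Let $r_\theta(p)$ be the number of primes of $F_\theta$ above $p$. Set
$$f^\sharp(\nu)=\sum_{n\text{ of label }\nu}\epsilon(n)\hat f(n),\qquad d(\nu)=\sum_{\nu_\theta\ne\ast}d_\theta,$$
$$w(\nu)=d(\nu)+\sum_{\nu_\theta=0}d_\theta,\qquad z_p(\nu)=\sum_{\nu_\theta=0}r_\theta(p).$$

A *semicircle variable* has density $\frac1{2\pi}\sqrt{4-x^2}$ on $[-2,2]$. Take independent semicircle variables $\xi_{v,\mu}$, one for each $\theta$, each prime $v\mid p$ of $F_\theta$, and each $\mu\in F_\theta^\times$. If $f^\sharp\not\equiv0$, let $w_f=\min\{w(\nu):f^\sharp(\nu)\neq0\}$ and put
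$$X_{f,p}=\sum_{w(\nu)=w_f}(-1)^{z_p(\nu)}f^\sharp(\nu)\prod_{\theta:\,\nu_\theta\in F_\theta^\times}\ \prod_{v\mid p\text{ in }F_\theta}\xi_{v,\nu_\theta}.\tag{1}$$
This variable is bounded. Its law depends on $p$ only through the numbers $r_\theta(p)$.

Finally, let $\tau_p$ be the least $s\geq1$ with $p\mid\det(A^s-1)$, and put $L_p=\min(\tau_p,p^{d/2})$. For an arc $I$ of the unit circle, of normalized length $|I|>0$, put
$$\varepsilon_p(I)=p^{-1/2}+\frac{\log(2+|I|L_p)}{|I|L_p}.$$
If $I$ is the whole circle, omit the second term.

### 1.4 New results

**Theorem 1 (limit law).** *Let $f\in C^\infty(\mathbb T^{2d})$ with $f^\sharp\not\equiv0$. For any Hecke basis put*
$$Z_j=p^{w_f/2}\Big(\langle \mathrm{Op}(f)\phi_j,\phi_j\rangle-\int f\Big).$$

*(a) For every polynomial $\Phi$ in $z,\bar z$ and every arc $I$,*
$$\frac1{|I|p^d}\sum_{\zeta_j\in I,\ \phi_j\ \mathrm{regular}}\Phi(Z_j)=\mathbb E\,\Phi(X_{f,p})+O_{A,f,\Phi}(\varepsilon_p(I)).$$
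*The number of non-regular $\phi_j$ with $\zeta_j\in I$ is $O(\varepsilon_p(I)|I|p^d)$.*

*(b) If no vector in the support of $\hat f$ has a null component, the word "regular" can be dropped from the sum in (a). This holds for every $f$ if $A$ has no nonzero invariant rational isotropic subspace.*

*(c) Let $p\to\infty$ with the $r_\theta(p)$ fixed and $\varepsilon_p(I_p)\to0$. Then the empirical distribution of all the $Z_j$ with $\zeta_j\in I_p$ converges to the law of $X_{f,p}$.*

For hyperbolic $A$ with $d=1$, and the whole circle, part (c) is the Kurlberg–Rudnick conjecture. In the setting of [Ke1], part (b) gives, for every $m\geq1$,
$$p^{-2}\sum_j|\langle T_p(n)\phi_j,\phi_j\rangle|^{2m}=p^{-\kappa m}\left(\Big(\frac1{m+1}\binom{2m}{m}\Big)^{\kappa}+O(p^{-1/2})\right).$$

The windows can be short. Suppose no eigenvalue of $A$ is a root of unity. Then $0<|\det(A^s-1)|\le e^{O(s)}$, so $\tau_p\gg\log p$ for every $p$. Moreover, only $O(Y^2)$ primes divide $\prod_{s\le Y}\det(A^s-1)$. So for each $\delta>0$, windows of length $p^{-1/2+\delta}$ are allowed along a density-one set of primes.

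**Theorem 2 (power saving).** *Let $n\neq0$ have label $\nu$ and no null component, and put $r=\sum_{n_\theta\neq0}r_\theta(p)$. For any Hecke basis, uniformly in intervals $\mathcal I\subset\mathbb R$,*
$$p^{-d}\#\{j:p^{d(\nu)/2}\langle T_p(n)\phi_j,\phi_j\rangle\in\mathcal I\}=\mathbb P(\xi_1\cdots\xi_r\in\mathcal I)+O_{A,n}(p^{-1/8}),$$
*where the $\xi_i$ are independent semicircle variables.*

This is Kelmer's Conjecture 6, with a rate.

For the variance we need a refinement. The *fine label* $\lambda$ of $n$ records its label and, for each null component, which of the two lines contains it. Define $f^\flat(\lambda)$ and $d(\lambda)$ in the same way as $f^\sharp(\nu)$ and $d(\nu)$.

**Theorem 3 (variance without the isotropy hypothesis).** *Let $f$ be real and smooth, with $f^\flat\not\equiv0$. Put $D=\min\{d(\lambda):f^\flat(\lambda)\ne0\}$. As the Hecke basis varies, the values of $S_2(f,p)$ form an interval $[s^-,s^+]$, where*
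$$p^{D}s^+=\sum_{d(\lambda)=D}|f^\flat(\lambda)|^2+O(p^{-1}),\qquad p^{D}s^-=\sum_{d(\nu)=D}2^{-z_p(\nu)}|f^\sharp(\nu)|^2+O(p^{-1}).$$

Without null vectors the two main terms coincide. Since $S_2(f,p)=S_2(\mathrm{Re}f,p)+S_2(\mathrm{Im}f,p)$, Theorem 3 contains the variance theorems of [Ke1] and [Ke2].

The arithmetic input is the following estimate. Let $k$ be a finite field of odd order $q$, let $\psi$ be a nontrivial additive character, and let $\Delta\in k^\times$. Let $T$ be the torus of elements $x=a+bJ$ with $a^2-\Delta b^2=1$, where now $J^2=\Delta$. The group $C=T(k)$ is cyclic of order $q-\eta$, where $\eta=1$ if $\Delta$ is a square and $\eta=-1$ otherwise.

For $x\neq1$ put $t(x)=b/(a-1)$. Then
$$(x+1)(x-1)^{-1}=t(x)J,\qquad t(x^{-1})=-t(x).\tag{2}$$
For $\mu\in k$ and a character $\chi$ of $C$, define
$$S(\mu,\chi)=-q^{-1/2}\sum_{x\in C,\ x\ne1}\chi(x)\psi(\mu t(x)).$$
This is real by (2). Let $P_m$ be the polynomial with $P_m(2\cos\vartheta)=\sin((m+1)\vartheta)/\sin\vartheta$. Write $\mathbb E_\chi$ for the average over all characters.

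**Theorem 4.** *Let $\mu_1,\dots,\mu_r\in k^\times$ be distinct, where $r\geq1$, and let $m_1,\dots,m_r\ge1$. For every $x\in C$,*
$$\Big|\mathbb E_\chi\,\chi(x)\prod_{i}P_{m_i}(S(\mu_i,\chi))\Big|\le q^{-1/2}\Big(\prod_i(m_i+1)\Big)\sum_i m_i(m_i+2).$$

The case $x=1$ proves Kelmer's Conjecture 5, on the joint distribution of these sums, for both kinds of torus. We use Katz's computation of a geometric Tannakian group. The two additional steps are an exact Clebsch–Gordan recursion on the possibly non-split torus (Lemma 7) and a polynomial bound for the ranks of symmetric powers (Lemma 8).

## 2. Proof of Theorem 4

### 2.1 Cited facts

Fix a prime $\ell\nmid q$ and an identification $\overline{\mathbb Q}_\ell\cong\mathbb C$. Let $k_s$ be the extension of $k$ of degree $s$. For a complex $K$ on $T$, with trace function $\mathrm{tr}_K$, and a character $\chi$ of $T(k_s)$, put
$$\widehat K(\chi)=\sum_{x\in T(k_s)}\mathrm{tr}_K(x)\chi(x).$$
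Write $K*L$ for convolution with compact support, so that $\widehat{K*L}=\widehat K\widehat L$.

Over $\bar k$ we have $T\cong\mathbb G_m$. For perverse $K$, let $\mathrm{eu}(K)$ be its Euler characteristic and $\mathrm{rk}(K)$ the generic rank of $\mathcal H^{-1}(K)$. Both are additive in exact sequences. We use the following published results.

**(F1)** The simple perverse sheaves over $\bar k$ are the skyscrapers $\delta_a$, which have $\mathrm{eu}=1$, and the shifts $\mathcal G[1]$ of irreducible middle-extension sheaves [BBD]. For any constructible sheaf $\mathcal F$, the Grothendieck–Ogg–Shafarevich formula reads
$$\mathrm{eu}(\mathcal F[1])=\mathrm{Sw}_0\mathcal F+\mathrm{Sw}_\infty\mathcal F+\sum_{a\in\bar k^\times}(\mathrm{rank}\,\mathcal F-\dim\mathcal F_a+\mathrm{Sw}_a\mathcal F).\tag{3}$$
A perverse sheaf is *negligible* if $\mathrm{eu}=0$. Equivalently, all its geometric composition factors are shifted Kummer sheaves. A Kummer sheaf is a tame lisse sheaf of rank one on $\mathbb G_m$.

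**(F2)** [GL; Ka1, Chs. 2–3] Modulo negligible objects, perverse sheaves over $\bar k$ form a neutral Tannakian category. Its unit is $\delta_1$, its dimension function is $\mathrm{eu}$, and its duality is Verdier duality followed by pullback under inversion.

If $L$ is simple and non-negligible, then $K*L$ is perverse for every perverse $K$, and it represents the tensor product. If $K$ is also simple and non-negligible, then the convolution without supports $K*_*L$ is perverse too, and $K*L\to K*_*L$ has negligible kernel.

**(F3)** [Ka1, Ch. 14] For any nontrivial additive character $\psi'$ of a finite field of odd characteristic, the object $\mathcal L_{\psi'((z+1)/(z-1))}[1]$ on $\mathbb G_m$ has geometric Tannakian group $\mathrm{SL}_2$, in its standard representation.

**(F4)** [D; BBD, §5] Direct image with compact support preserves weights $\le0$, and ordinary direct image preserves weights $\geq0$. Both conditions pass to perverse subquotients.

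Let $K,L$ be perverse, geometrically simple, and pure of weight $0$. As $s\to\infty$, the sum $\sum_{x\in T(k_s)}\mathrm{tr}_K(x)\overline{\mathrm{tr}_L(x)}$ tends to $1$ if $K=L$, and to $0$ if $K,L$ are geometrically non-isomorphic [Ka3, §1.7]. By Parseval, this sum equals $\mathbb E_\chi\widehat K\overline{\widehat L}$.

**(F5)** (Goursat–Kolchin–Ribet [Ka2, §1.8].) Let $G\subset\mathrm{SL}_2^r$ be a closed subgroup surjecting onto each factor. Then $G=\mathrm{SL}_2^r$, unless two of the $r$ standard representations of $G$ differ by a twist by a character of $G$.

We record two consequences.

**(i)** If $K$ is geometrically simple, non-negligible, and of weights $\le0$, then $|\widehat K(\chi)|\le\mathrm{eu}(K)$ for every $\chi$.

**(ii)** If $N$ is negligible, then $\widehat N(\chi)\neq0$ for at most $\mathrm{rk}(N)$ characters of $T(k_s)$.

To see these, note that the Lang character sheaves $\mathcal L_\chi$ are geometrically Kummer sheaves, and are geometrically distinct for distinct $\chi$. In (i), $H^*_c(T_{\bar k},K\otimes\mathcal L_\chi)$ lies in degree $0$, has dimension $\mathrm{eu}(K)$, and has weights $\le0$. For (ii), a nontrivial Kummer sheaf has no compactly supported cohomology. Both claims now follow from the trace formula.

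### 2.2 Four lemmas

For $\mu\ne0$ let $M_\mu=\mathcal L_{\psi(\mu t)}(1/2)[1]$, extended by zero at $x=1$. It has Swan conductor $1$ at that point and is unramified elsewhere, including at $0$ and $\infty$. So it is geometrically simple and pure of weight $0$, with $\mathrm{rk}=1$ and $\mathrm{eu}=2$.

Over $k$ we have $\widehat M_\mu(\chi)=S(\mu,\chi)$, so $|S(\mu,\chi)|\le2$ by (i). By (2), $\widehat M_\mu$ is real over every $k_s$. In the coordinate $z=a+b\sqrt\Delta$ we have $t=\Delta^{-1/2}(z+1)/(z-1)$. Thus (F3), applied over $k_2$, shows that $M_\mu$ has geometric group $\mathrm{SL}_2$.

The first two lemmas follow ideas of [Ka1, Chs. 13 and 28].

**Lemma 5.** *For distinct $\mu_i\in k^\times$, the geometric Tannakian group of $\bigoplus_{i=1}^r M_{\mu_i}$ is $\mathrm{SL}_2^r$.*

*Proof.* Otherwise (F5) gives $i\neq j$ and a simple perverse sheaf $L$, with $\mathrm{eu}(L)=1$, such that $M_{\mu_i}\cong M_{\mu_j}*L$ modulo negligible objects. Taking determinants shows that $L$ is self-dual in the sense of (F2).

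Suppose $L=\mathcal G[1]$ is not a skyscraper. Self-duality gives $\mathrm{Sw}_0\mathcal G=\mathrm{Sw}_\infty\mathcal G$, so both vanish by (3). Twisting by a Kummer sheaf preserves self-duality and $\mathrm{eu}$. After such a twist, we may assume that the inertia invariants $\mathcal G^{I_0}$ are nonzero. Tame inertia is procyclic, so self-duality then gives $\mathcal G^{I_\infty}\ne0$.

Since $\mathcal G$ is irreducible and not Kummer, it has no global sections and $H^2_c(\mathbb G_m,\mathcal G)=0$. The boundary sequence for $\mathbb G_m\subset\mathbb P^1$ therefore embeds $\mathcal G^{I_0}\oplus\mathcal G^{I_\infty}$ in $H^1_c(\mathbb G_m,\mathcal G)$, which has dimension $\mathrm{eu}(L)=1$. This is a contradiction.

So $L=\delta_a$, and $M_{\mu_i}$ is a translate of $M_{\mu_j}$. Comparing singular points gives $a=1$. Then $\mathcal L_{\psi((\mu_i-\mu_j)t)}$ is geometrically trivial. This is impossible, since it has Swan conductor $1$ at $x=1$. ∎

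**Lemma 6.** *Over $\bar k$, let $K=\mathcal F[1]$ and $L=\mathcal G[1]$ be perverse, with $\mathcal F,\mathcal G$ sheaves and $L$ simple and non-negligible. Then*
$$\mathrm{rk}(K*L)\le \mathrm{rk}(K)\,\mathrm{eu}(L)+\mathrm{eu}(K)\,\mathrm{rk}(L).$$

*Proof.* Let $\mathcal G'$ be the pullback of $\mathcal G$ under $z\mapsto a/z$. For generic $a$, base change gives $\mathrm{rk}(K*L)=\mathrm{eu}((\mathcal F\otimes\mathcal G')[1])$. Also, for generic $a$, the singularities of $\mathcal F$ and $\mathcal G'$ in $\mathbb G_m$ are disjoint.

Apply (3). At a point of $\mathbb G_m$, the local term of one sheaf is multiplied by the rank of the other. At $0$ and $\infty$, a tensor product of pieces of slopes $\alpha,\beta$ has slopes at most $\max(\alpha,\beta)\le\alpha+\beta$. Summing the local terms gives the inequality. ∎

**Lemma 7.** *Let $M=M_\mu$. There are geometrically simple perverse sheaves $V_0=\delta_1$, $V_1=M$, $V_2,\dots$ on $T$ over $k$, pure of weight $0$, such that $V_m$ represents $\mathrm{Sym}^mM$ geometrically and, over every $k_s$,*
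$$\widehat V_m\widehat M=\widehat V_{m+1}+\widehat V_{m-1}+\widehat N_m\tag{4}$$
*for some negligible perverse sheaf $N_m$.*

*Proof.* For $m=0$, take $V_{-1}=N_0=0$. Let $m\geq1$, and suppose $V_0,\dots,V_m$ have been constructed, with (4) holding for smaller indices.

By Clebsch–Gordan, $V_m*M$ has exactly two non-negligible geometric composition factors. They represent $\mathrm{Sym}^{m+1}M$ and $\mathrm{Sym}^{m-1}M$, so their Euler characteristics are $m+2$ and $m$.

A simple perverse sheaf over $k$ splits over $\bar k$ into Galois-conjugate simple objects, which all have the same Euler characteristic. Since $m+2$, $m$ and $0$ are distinct, $V_m*M$ has exactly two non-negligible composition factors over $k$, and both are geometrically simple. Call them $V_{m+1}$ and $V'$. Let $N_m$ be the direct sum of the other factors.

By (F2), $V_{m+1}$ and $V'$ occur in the image of $V_m*M\to V_m*_*M$. So they are pure of weight $0$ by (F4). By Schur's lemma, $V'\cong V_{m-1}\otimes\alpha^{\deg}$ for some $\alpha$ with $|\alpha|=1$. This gives (4) over $k_s$, but with $\alpha^s\widehat V_{m-1}$ in place of $\widehat V_{m-1}$.

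It remains to show $\alpha=1$. Let $s\to\infty$. By (i) and (ii), the transforms of $M$ and of the $V_i$ are bounded, and the negligible terms affect only $O(1)$ characters. Orthogonality (F4) gives
$$\mathbb E_\chi\big[(\widehat V_m\widehat M)\,\overline{\widehat V_{m-1}}\big]=\alpha^s+o(1).$$
Since $\widehat M$ is real, the same average equals
$$\mathbb E_\chi\big[\widehat V_m\,\overline{\widehat M\widehat V_{m-1}}\big]=\mathbb E_\chi\big[\widehat V_m\,\overline{(\widehat V_m+\widehat V_{m-2})}\big]+o(1)=1+o(1).$$
Hence $\alpha^s\to1$, which forces $\alpha=1$. ∎

**Lemma 8.** *Put $b_m=\binom{m+2}3$. Then $\mathrm{rk}(V_m)\le b_m$. Moreover $\widehat V_m(\chi)=P_m(S(\mu,\chi))$ for all but at most $b_m$ characters of $C$.*

*Proof.* For $m\geq1$, Lemma 6 gives
$$\mathrm{rk}(V_{m+1})+\mathrm{rk}(V_{m-1})+\mathrm{rk}(N_m)\le2\,\mathrm{rk}(V_m)+m+1.$$
Also $b_{m+1}-2b_m+b_{m-1}=m+1$. So $u_m=b_m-\mathrm{rk}(V_m)$ satisfies $u_0=u_1=0$ and
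$$u_{m+1}-2u_m+u_{m-1}\geq\mathrm{rk}(N_m).$$
Summing gives $u_m-u_{m-1}\ge\sum_{i<m}\mathrm{rk}(N_i)\geq0$. Hence $u_m\geq\sum_{i<m}\mathrm{rk}(N_i)$, that is,
$$\mathrm{rk}(V_m)+\sum_{i<m}\mathrm{rk}(N_i)\le b_m.$$
By (ii), outside a set of at most $b_m$ characters, all the $\widehat N_i$ with $i<m$ vanish. There (4) is the recursion $yP_i(y)=P_{i+1}(y)+P_{i-1}(y)$. ∎

### 2.3 Completion of the proof

Put $H=\prod(m_i+1)$ and $c=\sum m_i(m_i+2)$. The trivial bound in Theorem 4 is $H$, so we may assume $c\le\sqrt q$.

Let $V^{(i)}$ be the sheaf $V_{m_i}$ attached to $\mu_i$, and let $K=V^{(1)}*\cdots*V^{(r)}$. This is perverse of weights $\le0$. By Lemma 5, it represents an irreducible representation of $\mathrm{SL}_2^r$ of dimension $H\geq2$. So none of its geometric composition factors is a skyscraper.

By (F1), $K=\mathcal F[1]$, where $\mathcal F$ is geometrically a successive extension of middle-extension sheaves. In particular, every stalk of $\mathcal F$ has dimension at most $\mathrm{rk}(K)$. The same reasoning applies to each partial convolution, so Lemmas 6 and 8 give
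$$\frac{\mathrm{rk}(K)}{H}\le\sum_i\frac{b_{m_i}}{m_i+1}=\frac c6 .$$
The stalks of $\mathcal F$ have weights $\le-1$. By Fourier inversion,
$$|\mathbb E_\chi\,\chi(x)\widehat K(\chi)|=|\mathrm{tr}_K(x^{-1})|\le \frac{cH}{6\sqrt q}.$$

By Lemma 8, $\widehat K(\chi)=\prod_i P_{m_i}(S(\mu_i,\chi))$ with at most $\sum b_{m_i}\le c^2/6$ exceptions. Both sides are bounded by $H$. So the exceptions change the average by at most
$$\frac{Hc^2}{3(q-1)}\le \frac{cH}{2\sqrt q}.$$
Adding the two bounds proves Theorem 4. ∎

## 3. Matrix elements as exponential sums

The factorization and formula (5) below are essentially those of [Ke2, GH]. We include proofs to fix normalizations and to cover null vectors.

### 3.1 Factorization

For large $p$, the matrix $A \bmod p$ has distinct eigenvalues, and $\Omega$ and $Q$ can be reduced modulo $p$. We have $\mathbb F_p[R]=\prod_vk_v$. Here $v$ runs over the primes above $p$ in all the $F_\theta$, and $k_v$ is the residue field, of order $q_v$. The product of the $q_v$ belonging to one $\theta$ is $p^{d_\theta}$.

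Correspondingly $\mathbb F_p^{2d}=\bigoplus E_v$, where $(E_v,\Omega_v)$ is a symplectic plane over $k_v$, and $\omega=\sum_v\mathrm{Tr}_{k_v/\mathbb F_p}\Omega_v$. The commutant of $A$ is $\mathbb F_p[A]=\prod k_v[J]$. Hence $C_p=\prod C_v$, where $C_v$ is the group of Theorem 4 for $k=k_v$ and $\Delta=R^2-4$.

Let $\psi_v=e(\mathrm{Tr}_{k_v/\mathbb F_p}(\cdot)/p)$. By the Stone–von Neumann theorem we may identify $W(n)=\bigotimes W_v(n_v)$. Here $W_v$ acts on a space of dimension $q_v$, and
$$W_v(m)W_v(n)=\psi_v(\Omega_v(m,n)/2)\,W_v(m+n).$$
Up to phase, $U(B)=\bigotimes U_v(B_v)$ for $B\in C_p$.

### 3.2 One factor

We drop the index $v$. Since $C$ is cyclic, phases can be chosen so that $U$ is a representation of $C$.

For $x=a+bJ\ne1$ we have $\det(x-1)=2-2a\ne0$. So $C$ acts freely on $E\setminus\{0\}$. If $Q(n)\ne0$, then $n,nJ$ is a basis of $E$, and $Q(n(a+bJ))=(a^2-\Delta b^2)Q(n)$ for all $a,b\in k$. Therefore the nonzero orbits are the sets $\{Q=\mu\}$ with $\mu\neq0$, together with the two punctured null lines when $\eta=1$.

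Conjugation by $U(x)$ permutes the basis $\{W(n)\}$ of the operator algebra. For $x\ne1$ it fixes only $W(0)$, so $|\mathrm{Tr}\,U(x)|^2=1$. The multiplicities of the characters of $C$ in $U$ therefore satisfy
$$\sum_\chi\mathrm{mult}(\chi)=q,\qquad\sum_\chi\mathrm{mult}(\chi)^2=\frac{q^2+|C|-1}{|C|}=q+\eta+1.$$
It follows that $\sum_\chi(\mathrm{mult}(\chi)-1)^2=1$. So one character has multiplicity $1+\eta$, and all others have multiplicity $1$. Twist $U$ so that the exceptional character is trivial. Then $\mathrm{Tr}\,U(x)=\eta$ for $x\neq1$.

Let $\Pi_\chi$ be the projection onto the $\chi$-eigenspace, and put $a_n(\chi)=\mathrm{Tr}(\Pi_\chi W(n))$.

**Lemma 9.** *For $n\neq0$,*
$$a_n(\chi)=\frac\eta{|C|}\sum_{x\ne1}\chi(x)\psi(Q(n)t(x))=-\eta\frac{\sqrt q}{|C|}S(Q(n),\chi).\tag{5}$$
*In particular, $a_n(\chi)=-1/(q-1)$ if $n$ is null and $\chi\neq1$. If $Q(n)\ne0$, then $\|\Pi_\chi W(n)\Pi_\chi\|\ll q^{-1/2}$ for every $\chi$.*

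*Proof.* For $x\neq1$ write $n=m(x-1)$. Then
$$W(mx)U(x)W(-mx)=W(mx)W(-m)U(x)=\psi(-\Omega(mx,m)/2)\,W(n)U(x).$$
By (2),
$$\tfrac12\Omega(mx,m)=\tfrac14\Omega(m(x-1),m(x+1))=-t(x)Q(n).$$
Taking traces gives $\mathrm{Tr}(W(n)U(x))=\eta\,\psi(-t(x)Q(n))$. Also $\mathrm{Tr}\,W(n)=0$. Substituting $\Pi_\chi=|C|^{-1}\sum_x\chi(x)U(x^{-1})$ proves (5).

For $\chi\neq1$, the norm bound follows from $|S|\le2$. For $\chi=1$, only $\eta=1$ matters. In a symplectic eigenbasis of $J$, write $n=(n_1,n_2)$, where $n_1n_2\ne0$. We may realize $W(n)$ on $\ell^2(k)$ by
$$W(n)\phi(y)=\psi(n_1n_2/2+n_2y)\phi(y+n_1),$$
with $C$ acting by dilations. The invariant space is spanned by the unit vectors $\mathbf 1_{\{0\}}$ and $q^{-1/2}\mathbf 1_k$, whose inner product is $q^{-1/2}$. The two diagonal coefficients of $W(n)$ on these vectors vanish, and the two off-diagonal ones have modulus $q^{-1/2}$. The bound follows. ∎

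Thus the regular eigenfunctions are, up to phase, the vectors $\phi_\chi$ indexed by characters $\chi=(\chi_v)$ of $C_p$ with every $\chi_v\neq1$. They satisfy
$$\langle W(n)\phi_\chi,\phi_\chi\rangle=\prod_va_{n_v}(\chi_v).\tag{6}$$
Every joint eigenspace has dimension at most $2^d$. Also $|C_p|=p^d(1+O(1/p))$, and there are $O(p^{d-1})$ non-regular eigenfunctions in a Hecke basis.

### 3.3 Truncation

Let $\mathcal B=\{n\in\mathbb Z^{2d}:0<|n|\le p^{1/(4d)}\}$, and let $f_p$ be the part of the Fourier series of $f$ supported on $\mathcal B$. Since $f$ is smooth, the quantities
$$\Big\|\mathrm{Op}(f)-\int f-\mathrm{Op}(f_p)\Big\|,\qquad\sum_\nu|f^\sharp(\nu)-f_p^\sharp(\nu)|,\qquad\sum_\lambda|f^\flat(\lambda)-f_p^\flat(\lambda)|\tag{7}$$
are smaller than every fixed power of $1/p$.

**Lemma 10.** *Let $m,n\in\mathcal B$, and let $v\mid p$ be a prime of $F_\theta$. Each of $\Omega_\theta(m,n)$, $Q_\theta(n)$, $Q_\theta(m)-Q_\theta(n)$ and $n_\theta$ vanishes modulo $v$ if and only if it is zero. Consequently $m,n$ lie in the same $C_p$-orbit modulo $p$ if and only if they have the same fine label $\lambda$. That orbit has $p^{d(\lambda)}(1+O(1/p))$ elements.*

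*Proof.* After multiplication by a fixed integer, the first three quantities are algebraic integers whose conjugates are $O(p^{1/(2d)})$. Their norms are $O(p^{1/2})$, so a nonzero one cannot be divisible by $v$.

The claim for $n_\theta$ follows by letting $m$ run over the standard basis, since $\Omega_\theta$ and $\Omega_v$ are nondegenerate. Two null vectors lie on the same line exactly when $\Omega$ vanishes on the pair. The description of the orbits in §3.2 finishes the proof. ∎

## 4. Proofs of Theorems 1 and 2

Put $X_{v,\mu}(\chi)=-\eta_vS_v(\mu \bmod v,\chi_v)$, where $S_v$ is the sum $S$ for the factor $v$.

### Proof of Theorem 1

Changing the phase of $U(A)$ only rotates $I$. So we may assume that $U(A)$ acts on the $\chi$-eigenspace by $\chi(A)$.

**Step 1: approximation by a polynomial.** Let $\phi_\chi$ be regular, and let $n\in\mathcal B$ have label $\nu$. By (6) and Lemmas 9 and 10,
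$$\langle W(n)\phi_\chi,\phi_\chi\rangle=(-1)^{z_p(\nu)}p^{-w(\nu)/2}\big(1+O(1/p)\big)\prod_{\theta:\,\nu_\theta\in F_\theta^\times}\ \prod_{v\mid p\text{ in }F_\theta}X_{v,\nu_\theta}(\chi).$$
By (5), the left side depends on $n$ only through $\nu$. We may therefore group the Fourier series of $f_p$ by labels.

Labels with $w(\nu)<w_f$ contribute negligibly to the normalized matrix element $Z_\chi$, by (7). Labels with $w(\nu)>w_f$ contribute $O(p^{-1/2})$. Hence
$$Z_\chi=G(\chi)+O(p^{-1/2}),\tag{8}$$
where $G(\chi)$ is the expression (1) with $f_p^\sharp$ in place of $f^\sharp$ and $X_{v,\mu}(\chi)$ in place of $\xi_{v,\mu}$. The function $G$ is defined on all characters of $C_p$, and it is $O(1)$.

**Step 2: Fourier coefficients.** Put $g(\chi)=\Phi(G(\chi))$. This is a polynomial in the $X_{v,\mu}$. Its degree, and the sum of the absolute values of its coefficients, are bounded independently of $p$. By Lemma 10, for each $v$ the indices $\mu$ that occur are distinct and nonzero modulo $v$.

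Each monomial is a product $\prod_v\mathcal M_v$, where $\mathcal M_v$ involves only variables with index $v$ and may equal $1$. Expand $\mathcal M_v$ in products of the polynomials $P_m$. These are orthonormal for the semicircle law, so the constant term is $\mathbb E\,\mathcal M_v(\xi)$. Theorem 4 and the symmetry of the semicircle law give
$$\mathbb E_{\chi_v}\big[\chi_v(x)\mathcal M_v(X)\big]=\mathbf 1_{x=1}\,\mathbb E\,\mathcal M_v(\xi)+O(q_v^{-1/2})\qquad(x\in C_v).$$

For uniform $\chi$, the components $\chi_v$ are independent. If $0<|s|<\tau_p$, then $A_v^s\neq1$ for every $v$. Multiplying over $v$, summing over monomials, and using (7), we obtain
$$\mathbb E_\chi\, g=\mathbb E\,\Phi(X_{f,p})+O(p^{-1/2}),\qquad \mathbb E_\chi\big[g(\chi)\chi(A)^s\big]\ll p^{-d/2}\quad(0<|s|<\tau_p).\tag{9}$$

**Step 3: windows.** Let $L=\lfloor L_p\rfloor$. Selberg's polynomials [M, Ch. 1] are trigonometric polynomials $h^\pm$ of degree less than $L$, with $h^-\le\mathbf 1_I\le h^+$ and mean values $|I|\pm1/L$. It follows that $|\widehat{h^+}(s)|\le\min(|I|,1/|s|)+1/L$, and so
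$$\sum_{0<|s|<L}|\widehat{h^+}(s)|\ll\log(2+|I|L).$$
Since $\mathbb E_\chi\,\chi(A)^s=0$ for $0<|s|<L$, we have $\mathbb E_\chi(h^+-h^-)(\chi(A))=2/L$. As $g$ is bounded, replacing $\mathbf 1_I$ by $h^+$ costs $O(1/L)$. Then (9) and the inequality $p^{-d/2}\le1/L$ give
$$\mathbb E_\chi\big[g(\chi)\mathbf 1_I(\chi(A))\big]=|I|\big(\mathbb E\,\Phi(X_{f,p})+O(\varepsilon_p(I))\big).\tag{10}$$
For the whole circle, (10) is the first formula in (9).

**Step 4: non-regular characters.** Fix $v$, and count the characters with $\chi_v=1$ and $\chi(A)\in I$. If $v$ is the only factor, there is at most one.

Otherwise choose $v'\neq v$. The values $\chi_{v'}(A_{v'})$ are uniformly distributed on a group of at least $\tau_p$ roots of unity. Fixing the other components shows that the count is $O(p^{d-1}(|I|+1/\tau_p))$.

In both cases the count is $O(\varepsilon_p(I)|I|p^d)$. Multiplicities are bounded, so this proves the last assertion of (a). Now remove these characters from (10) and insert (8). By (10) with $\Phi=1$, the number of remaining terms is $O((1+\varepsilon_p(I))|I|p^d)$, so the error from (8) is acceptable. This proves (a).

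**Step 5: parts (b) and (c).** For any Hecke eigenfunction $\phi$, the number $\langle W(n)\phi,\phi\rangle$ is constant on $C_p$-orbits. Let $n\in\mathcal B$ have no null component. By Lemma 10, this number depends only on the label $\nu$ of $n$. By the norm bound in Lemma 9, applied to each tensor factor, it is $O(p^{-d(\nu)/2})$.

Under the hypothesis of (b), all labels that occur have $w(\nu)=d(\nu)$. Grouping by labels as in Step 1 gives $Z_j=O(1)$ for every $j$. Together with Step 4, this proves (b).

For (c), the regular $Z_j$ are uniformly bounded by (8), and their moments converge by (a). So they converge in distribution. The non-regular eigenfunctions form a vanishing proportion of those in the window. ∎

### Proof of Theorem 2

First work over one field. For $\mu\neq0$, write $S(\mu,\chi)=2\cos\vartheta_\chi$. We have $2\cos m\vartheta=(P_m-P_{m-2})(2\cos\vartheta)$ for $m\geq1$, with $P_{-1}=0$. So by Theorem 4, $\mathbb E_\chi\cos m\vartheta_\chi$ differs from its semicircle value by $O(m^3q^{-1/2})$.

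Apply the Erdős–Turán inequality to the points $\pm\vartheta_\chi$, with the bounded reference density $\pi^{-1}\sin^2\vartheta$. For every $Y\geq1$, the discrepancy over intervals is
$$\ll \frac1Y+\sum_{m\le Y}\frac{m^3q^{-1/2}}m\ll \frac1Y+Y^3q^{-1/2}.$$
Taking $Y=q^{1/8}$ gives $O(q^{-1/8})$.

By (5) and (6), the empirical law in Theorem 2 is within $O(1/p)$ in total variation of the law of
$$\epsilon(n)\prod_{\theta:\,n_\theta\neq0}\ \prod_{v\mid p\text{ in }F_\theta}\frac{q_v}{|C_v|}X_{v,\nu_\theta}(\chi),$$
with $\chi$ uniform. The $r$ factors are independent. Since $q_v/|C_v|=1+O(1/p)$, each factor has discrepancy $O(p^{-1/8})$ from the semicircle law.

Replace the factors by semicircle variables one at a time. Conditionally on the other factors, the event that the product lies in $\mathcal I$ confines the remaining factor to an interval. So each replacement costs $O(p^{-1/8})$. The sign $\epsilon(n)$ does not affect the resulting symmetric law. ∎

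## 5. Proof of Theorem 3

Let $H=\mathrm{Op}(f)-\int f$, which is self-adjoint. Let $H_\chi$ be its compression to a nonzero joint eigenspace. In any orthonormal basis of that space, the sum of the squared diagonal entries of $H_\chi$ lies between $(\mathrm{Tr}H_\chi)^2/\mathrm{mult}(\chi)$ and $\mathrm{Tr}H_\chi^2$.

The upper value is attained by an eigenbasis of $H_\chi$. The lower value is attained by the discrete Fourier transform of that basis. All intermediate values occur, because the unitary group is connected. Hence the values of $S_2(f,p)$ form an interval with endpoints
$$s^+=p^{-d}\sum_\chi\mathrm{Tr}H_\chi^2,\qquad s^-=p^{-d}\sum_{\mathrm{mult}(\chi)>0}\frac{(\mathrm{Tr}H_\chi)^2}{\mathrm{mult}(\chi)}.$$
By (7), we may replace $H$ by $\mathrm{Op}(f_p)$.

**The upper endpoint.** The operator $\bigoplus H_\chi$ is the average of $U(B)^{-1}HU(B)$ over $B\in C_p$. By Lemma 10 it equals
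$$\sum_\lambda \frac{f_p^\flat(\lambda)}{|O_\lambda|}\sum_{n\in O_\lambda}W(n),$$
where $\lambda$ runs over the fine labels occurring in $\mathcal B$ and the $O_\lambda$ are distinct orbits. The $W(n)$ are orthonormal for the inner product $p^{-d}\mathrm{Tr}(XY^*)$. Thus $s^+=\sum_\lambda|f_p^\flat(\lambda)|^2/|O_\lambda|$. Lemma 10 and (7) give the stated formula.

**The lower endpoint.** Traces and multiplicities factor over $v$. With $c_n=\epsilon(n)\hat f(n)$, we get
$$s^-=\sum_{m,n\in\mathcal B}c_m\overline{c_n}\prod_v\beta_v(m_v,n_v),$$
where on one factor
$$\beta(m,n)=\frac1q\sum_{\mathrm{mult}(\chi)>0}\frac{a_m(\chi)\overline{a_n(\chi)}}{\mathrm{mult}(\chi)}.$$
Since $a_0(\chi)=\mathrm{mult}(\chi)$, we have $\beta(0,0)=1$. Since $\mathrm{Tr}\,W(m)=0$ for $m\ne0$, we also have $\beta(m,0)=\beta(0,m)=0$.

Now let $m,n\neq0$. By (5), $\beta(m,n)$ depends only on $Q(m)$ and $Q(n)$. By (2), $t$ is injective on $C\setminus\{1\}$, so it omits at most two values in $k$. Hence $\sum_{x\ne1}\psi(\mu t(x))=O(1)$ for $\mu\ne0$. From (5) and Parseval,
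$$\sum_\chi a_m(\chi)\overline{a_n(\chi)}=\mathbf 1_{Q(m)=Q(n)}+O(1/q),\qquad a_n(1)=\mathbf 1_{Q(n)=0}+O(1/q).$$
If $\eta=1$, the trivial character has weight $1/2$ in $\beta$. If $\eta=-1$, then $a_n(1)=0$ and there are no null vectors. In both cases,
$$q\,\beta(m,n)=\mathbf 1_{Q(m)=Q(n)}-\tfrac12\mathbf 1_{Q(m)=Q(n)=0}+O(1/q).$$

Return to $m,n\in\mathcal B$, with labels $\nu,\nu'$. By Lemma 10, $\prod_v\beta_v(m_v,n_v)$ depends only on these labels. It vanishes unless $\nu$ and $\nu'$ have $\ast$ in the same places, and in that case it equals
$$p^{-d(\nu)}\big(2^{-z_p(\nu)}\mathbf 1_{\nu=\nu'}+O(1/p)\big).$$
Finally, $f^\sharp(\nu)$ is the sum of $f^\flat(\lambda)$ over the fine labels refining $\nu$, so it vanishes when $d(\nu)<D$. Summing over labels and using (7) gives the formula for $s^-$. ∎

## References

[BBD] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).

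[BS] A. Bah, K. V. Shuddhodan, *Uniform stratified vanishing and equidistribution on $\mathbb G_m^d$*, arXiv:2608.00304.

[D] P. Deligne, *La conjecture de Weil II*, Publ. Math. IHÉS 52 (1980).

[F] J. Fresán, *Équirépartition de sommes exponentielles (travaux de Katz)*, Séminaire Bourbaki 1141, arXiv:1910.08572.

[FFK] A. Forey, J. Fresán, E. Kowalski, *Arithmetic Fourier transforms over finite fields*, arXiv:2109.11961.

[GH] S. Gurevich, R. Hadani, *Proof of the Kurlberg–Rudnick rate conjecture*, C. R. Math. 342 (2006), 69–72; and *Bounds on certain higher-dimensional exponential sums via the self-reducibility of the Weil representation*, arXiv:math/0612765.

[GL] O. Gabber, F. Loeser, *Faisceaux pervers $\ell$-adiques sur un tore*, Duke Math. J. 83 (1996).

[Ka1] N. Katz, *Convolution and Equidistribution*, Ann. of Math. Studies 180 (2012).

[Ka2] N. Katz, *Exponential Sums and Differential Equations*, Ann. of Math. Studies 124 (1990).

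[Ka3] N. Katz, *Moments, Monodromy, and Perversity*, Ann. of Math. Studies 159 (2005).

[Ke1] D. Kelmer, *On the quantum variance of matrix elements for the cat map on the 4-dimensional torus*, arXiv:math-ph/0501063.

[Ke2] D. Kelmer, *Arithmetic quantum unique ergodicity for symplectic linear maps of the multidimensional torus*, Ann. of Math. 171 (2010), 815–879. Numbering as in arXiv:math-ph/0510079.

[KR] P. Kurlberg, Z. Rudnick, *On the distribution of matrix elements for the quantum cat map*, Ann. of Math. 161 (2005), 489–507.

[KRR] P. Kurlberg, L. Rosenzweig, Z. Rudnick, *Matrix elements for the quantum cat map: fluctuations in short windows*, Nonlinearity 20 (2007), 2289–2304.

[KU] E. Kowalski, T. Untrau, *Wasserstein metrics and quantitative equidistribution of exponential sums over finite fields*, arXiv:2505.22059.

[M] H. Montgomery, *Ten Lectures on the Interface between Analytic Number Theory and Harmonic Analysis*, CBMS 84 (1994).

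[R] L. Rosenzweig, *On the fluctuations of matrix elements of the quantum cat map*, arXiv:0909.1410.

[Z] B. Zurbuchen, *Equidistribution for Tannakian monodromy groups*, arXiv:2602.21878.
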